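\documentclass{amsart}

\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\cs}{\langle\sigma\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ind}{Ind}
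\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GK}{GKdim}

\title{Tate cohomology and base change in the mod $p$ Langlands program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that base change for cyclic extensions of degree $p$ is governed by a purely local functor on mod $p$ representations of $p$-adic groups, namely Tate cohomology. The functor preserves admissibility. Our main result is that it sends the derived Hecke eigenspaces in completed cohomology over the larger field to the Frobenius twists of those over the smaller field, for any reductive group satisfying the Hasse principle. We deduce local-global compatibility at $p$ for base change of torsion classes, and a local description of certain Jacquet-Langlands transfers. For $\GL_2$ and an unramified extension we show that every irreducible admissible representation has a base change.
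\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is base change for representations of $p$-adic groups with coefficients in an algebraically closed field $k$ of characteristic $p$. Let $L'/L$ be a cyclic extension of $p$-adic fields, let $\sigma$ generate its Galois group, and let $\bH$ be a connected reductive group over $L$. Base change ought to relate representations of $H=\bH(L)$ to $\sigma$-fixed representations of $G=\bH(L')$. For complex representations the relation is pinned down by Shintani's character identity. For $p$-adic and mod $p$ representations no such identity is available, and beyond $\GL_2(\Q_p)$ there is no local Langlands correspondence to fall back on. The representations one wants to compare are the Hecke eigenspaces in completed cohomology, and their definition is global.

In \cite{Clo17} and \cite{Clo18} Clozel proposed a local construction for unramified extensions. It applies to rigid analytic representations of the pro-$p$ Iwahori subgroup, and it takes the tensor product of the twists of a representation by all the field embeddings. It was studied further by Ray \cite{Ray20}. Lahiri and Sorensen \cite{LS24} name its expected compatibility with Langlands base change as the main motivation for their work on rigid vectors in principal series. A representation of the Iwahori subgroup is not yet a representation of $G$, however, and the question behind this circle of ideas remains: is there a local operation which relates the eigenspaces over the two fields?

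We answer this question modulo $p$ when the degree is $p$. The operation goes in the direction opposite to Clozel's, and it undoes his tensor product (Lemma \ref{clozel}). For a representation $\Pi$ of $G\rtimes\cs$ put $N=1+\sigma+\cdots+\sigma^{p-1}$ and
$$
\T^0\Pi=\ker(1-\sigma)/\im(N),\qquad \T^1\Pi=\ker(N)/\im(1-\sigma).
$$
These Tate cohomology groups are smooth representations of $H$. They are subquotients of the restriction $\Pi|_H$, which is usually far from admissible. Our first result says that they are admissible nevertheless. It holds for any automorphism of order $p$.

\begin{thm}\label{adm}
Let $G$ be a $p$-adic Lie group, let $\sigma$ be a continuous automorphism with $\sigma^p=1$, and let $H=G^\sigma$. If $\Pi$ is an admissible representation of $G\rtimes\cs$ over $k$, then $\T^0\Pi$ and $\T^1\Pi$ are admissible representations of $H$, of Gelfand-Kirillov dimension at most that of $\Pi$.
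\end{thm}

Now let $F'/F$ be a cyclic extension of number fields of degree $p$, split at infinity (this is automatic for $p>2$). Any ramification is allowed at the finite places. Let $\bH$ be a connected reductive group over $F$ which satisfies the Hasse principle for $H^1$, for instance $\GL_n$, a simply connected group or an adjoint group. Put
$$
H=\bH(F\otimes\Q_p),\qquad G=\bH(F'\otimes\Q_p).
$$
We fix compatible tame levels as in Section \ref{fixed}, and we let $C_F$ and $C_{F'}$ be the complexes computing the mod $p$ completed cohomology $\widetilde{H}^*_F$ and $\widetilde{H}^*_{F'}$ of $\bH$ over the two fields.

Let $v_1,\ldots,v_m$ be distinct places of $F$ away from $p$ which split in $F'$, and let $x_j$ be a Hecke operator at $v_j$. The case to keep in mind is $x_j=T_{v_j}-a_j$ with $a_j\in k$. The \emph{derived eigenspace} $\bR_F$ is the Koszul complex of $x_1,\ldots,x_m$ acting on $C_F$. Each $x_j$ gives an operator at each of the $p$ places of $F'$ above $v_j$, and $\bR_{F'}$ is the Koszul complex of these $pm$ operators acting on $C_{F'}$. Thus $\bR_{F'}$ is cut out by the Langlands base change of the eigenvalues which cut out $\bR_F$. It is a complex of representations of $G\rtimes\cs$. Writing $(-)^{(p)}$ for the Frobenius twist, our main result is the following.

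\begin{thm}\label{main}
For every $n\in\Z$ there is an isomorphism of representations of $H$,
$$
\T^n(\bR_{F'})\;\simeq\;\bigoplus_i H^i(\bR_F)^{(p)}.
$$
In particular, if $\bR_{F'}$ and $\bR_F$ each have a single nonzero cohomology group, say $\Pi_{F'}$ and $\Pi_F$, then
$$
\T^0(\Pi_{F'})\simeq\T^1(\Pi_{F'})\simeq\Pi_F^{(p)}.
$$
\end{thm}

So the eigenspace over $F$ is obtained from the eigenspace over $F'$ by a functor which only involves the local groups. One may view this as a substitute for the Shintani identity. No Galois representations, Taylor-Wiles hypotheses or genericity conditions enter. When $\bH(F\otimes\mathbb{R})$ is compact, the hypothesis of the last assertion holds if the operators form regular sequences on completed homology, and then $\Pi_F$ and $\Pi_{F'}$ are the ordinary joint kernels. See \cite{GN22} and \cite{Sor26} for the flatness and dimension statements which are relevant to this condition.

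Replacing $\sigma$ by other elements of order $p$ in $G\rtimes\cs$, the same complex $\bR_{F'}$ also computes the eigenspaces of inner forms of $\bH$. For $\bH=\PGL_p$ this includes division algebras of degree $p$. See Theorem \ref{inner}.

Following Treumann and Venkatesh, we say that a $\sigma$-fixed irreducible admissible representation $\Pi$ of $G$ is \emph{linked} to an irreducible representation $\pi$ of $H$ if $\pi^{(p)}$ is a subquotient of $\T^0\Pi$ or $\T^1\Pi$. We think of $\Pi$ as a base change of $\pi$. The next result says that global base change induces this relation at $p$.

\begin{thm}\label{lg}
Let $\theta$ be a system of Hecke eigenvalues at split places, and let $\theta'$ be its base change to $F'$. Every irreducible subquotient of the generalized eigenspace $\widetilde{H}^*_{F,\theta}$ is linked to an irreducible subquotient of $\widetilde{H}^*_{F',\theta'}$.
\end{thm}

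For $\GL_2$ we can dispense with the assumption that $\pi$ occurs globally.

\begin{thm}\label{gl2}
Let $L'/L$ be unramified of degree $p$. Every irreducible admissible representation $\pi$ of $\GL_2(L)$ is linked to an irreducible admissible representation $\Pi$ of $\GL_2(L')$. If $\pi$ is supersingular, then so is every such $\Pi$.
\end{thm}

The idea of realizing functoriality by Tate cohomology is due to Treumann and Venkatesh \cite{TV16}. We take from them the notion of linkage, the use of Smith theory on locally symmetric spaces, and the comparison of Hecke operators by restriction to fixed points. Counting fixed points modulo $p$ also appears in \cite{Clo14}. The local theory in \cite[Sect.~6]{TV16} concerns places \emph{not} dividing $p$, and so does the later work of Ronchetti \cite{Ron16} and Feng \cite{Fen24}. As far as we know, the case of equal coefficient and residue characteristic has not been treated. These are the main differences.
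\begin{itemize}
\item Away from $p$ one has small open subgroups whose invariants form an exact functor commuting with Tate cohomology. There are no such subgroups here. We work instead over the Iwasawa algebra, and lift the norm $y\mapsto\prod_i\sigma^i(y)$ from its graded ring by an explicit formula.
\item Linkage only says that one representation occurs in another. Theorem \ref{main} computes the Tate cohomology of the entire eigenspace. This requires a comparison of complexes, which we obtain from a filtration by monomial supports and a zigzag of strictly commuting maps.
\item Theorem \ref{gl2} is proved locally, by making the gluing of injective modules from \cite{Pas04} and \cite{BP12} equivariant for $\sigma$.
\end{itemize}

We should say what is not proved. The method needs the degree to be $p$ and the coefficients to have characteristic $p$. Banach representations are covered only through the reductions of their lattices, and Clozel's proposal in characteristic zero remains open. We also do not show that $\T^i\Pi$ has finite length, or that a base change is unique.

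\section{Notation}

Throughout, $k$ is algebraically closed of characteristic $p$, and $V^{(p)}=V\otimes_{k,\lambda\mapsto\lambda^p}k$ for a $k$-vector space $V$. Representations of $p$-adic groups are smooth and defined over $k$. Let $K$ be a uniform open subgroup of such a group and let $\m\subset k[[K]]$ be the augmentation ideal. A representation $\Pi$ is admissible if $\Pi^K$ is finite-dimensional, or equivalently if the linear dual $\Pi^\vee$ is finitely generated over the noetherian ring $k[[K]]$. Hence admissibility passes to subquotients, and admissible representations satisfy the descending chain condition. For admissible $\Pi$ the dimension of $\Pi[\m^n]$ is a polynomial in $n$ for $n$ large. Its degree is $\GK\Pi$, which does not depend on $K$.

The group $\cs$ is cyclic of order $p$. For a bounded complex $C$ of $k[\sigma]$-modules, $\T^n(C)$ is the $n$th cohomology of the total complex of
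$$
\cdots\xrightarrow{\ N\ }C\xrightarrow{1-\sigma}C\xrightarrow{\ N\ }C\xrightarrow{1-\sigma}\cdots,
$$
indexed so that we recover $\T^0$ and $\T^1$ for a module. It only depends on $n$ modulo $2$. A \emph{$\T$-isomorphism} is a map inducing isomorphisms on all $\T^n$. We use the following standard facts.
\begin{itemize}
\item[(T1)] Short exact sequences give long exact sequences, and there is a spectral sequence $\T^a(H^b(C))\Rightarrow\T^{a+b}(C)$. The functors $\T^n$ commute with filtered colimits of uniformly bounded complexes.
\item[(T2)] $\T^n$ vanishes on induced complexes $\bigoplus_{i=0}^{p-1}\sigma^iD$.
\item[(T3)] If $\sigma$ acts trivially on $C$, then $\T^n(C)=\bigoplus_iH^i(C)$, since both $1-\sigma$ and $N$ are zero.
\item[(T4)] A map of bounded double complexes which is a $\T$-isomorphism on each column is a $\T$-isomorphism on total complexes.
\item[(T5)] (Smith's theorem, cf.\ \cite[Sect.~3]{TV16}.) Let $\cs$ act smoothly on a manifold $Z$ of dimension at most $d$. Then restriction of truncated singular cochains $\tau_{\le d}C^*(Z,k)\to\tau_{\le d}C^*(Z^\sigma,k)$ is a $\T$-isomorphism. Indeed, for an equivariant triangulation the relative cochains form a bounded complex of induced modules.
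\end{itemize}

\section{Admissibility}

In this section we prove Theorem \ref{adm}. As a $\Q_p[\sigma]$-module, $\Lie(G)$ is isomorphic to $\Q_p^a\oplus\Q_p(\zeta_p)^b$ for some $a,b$. Replace $G$ by $G\times\Z_p^b$, letting $\sigma$ act trivially on the second factor and letting that factor act trivially on $\Pi$. This does not affect admissibility or dimensions, for either $G$ or $H$. We may therefore assume that $\Lie(G)$ has a basis permuted by $\sigma$.

Multiply this basis by a large power of $p$ and let $\kk$ be its $\Z_p$-span. Then $K=\exp(\kk)$ is a $\sigma$-stable uniform open subgroup, and by the Campbell-Hausdorff formula $\exp$ induces a group isomorphism
\begin{equation}\label{bch}
\kk/p^2\kk\overset{\sim}{\longrightarrow}K/K^{p^2}.
\end{equation}
Put $\Lambda=k[[K]]$. By \cite[Thm.~7.24]{DDMS99} the $\m$-adic graded ring $S=\gr\Lambda$ is a polynomial ring on the symbols $y$ of the elements $\exp(Y)-1$, where $Y$ runs through our basis. These variables are permuted by $\sigma$. For each orbit $O$ in the basis let
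$$
y_O=\prod_{Y\in O}y\in S,\qquad h_O=\exp\Big(\sum_{Y\in O}Y\Big)\in K^\sigma .
$$
Since $\sigma$ permutes the monomials, $S^\sigma=S_0\oplus N(S)$, where $S_0$ is the polynomial ring generated by the $y_O$. The symbol of $h_O-1$ is $\sum_{Y\in O}y$, which is a norm when $|O|=p$. The next lemma shows that modulo norms $h_O-1$ has a more useful symbol.

\begin{lem}\label{lift}
For each orbit $O$ there is an element $\nu_O\in\Lambda^\sigma\cap\m^{|O|}$ with symbol $y_O$ such that $\nu_O\equiv h_O-1$ modulo $N(\Lambda)$.
\end{lem}

\begin{proof}
Take
$$
\nu_O=\sum_{I\subset O}(-1)^{|O|-|I|}\exp\Big(\sum_{Y\in I}Y\Big).
$$
This is fixed by $\sigma$. If $|O|=1$ there is nothing more to check, so let $|O|=p$. For $g\in K^{p^2}$ we have $g-1\in\m^{p^2}\subset\m^{p+1}$. By (\ref{bch}) it follows that $\nu_O\equiv\prod_{Y\in O}(\exp(Y)-1)$ modulo $\m^{p+1}$, which gives the symbol. The subsets $I$ other than $\varnothing$ and $O$ are permuted freely by $\sigma$, so they contribute a norm. The remaining two terms add up to $h_O+(-1)^p=h_O-1$.
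\end{proof}

Fix $i\in\{0,1\}$. Write $\pi=\T^i\Pi$, $M=\Pi^\vee$ and $D=\T^{1-i}M$. Then $D$ is the linear dual of $\pi$. The ring $\Lambda^\sigma$ acts on $D$, and $N(\Lambda)$ acts by zero. Indeed $N(\lambda)\mu=N(\lambda\mu)$ if $\mu\in M$ is fixed by $\sigma$, and $N(\lambda)\mu\equiv\lambda N(\mu)$ modulo $(1-\sigma)M$ for any $\mu$. Consequently $\nu_O$ acts on $D$ as $h_O-1$.

Write $D=\ker\alpha/\im\beta$ with $\{\alpha,\beta\}=\{1-\sigma,N\}$, and let $\Fil^n\subset D$ be the image of $\ker\alpha\cap\m^nM$. Let $\n$ be the augmentation ideal of $k[[K^\sigma]]$.

\begin{lem}\label{gen}
There is an $n_0\ge p$ such that $\Fil^n\subset\n\Fil^{n-p}+\Fil^{n+1}$ for all $n\ge n_0$.
\end{lem}

\begin{proof}
The module $\gr M$ is finitely generated over $S$, hence over the noetherian ring $S^\sigma$. Its subquotient $\T^{1-i}(\gr M)$ is killed by $N(S)$, by the computation just made. It is therefore finitely generated over $S_0$.

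Give $\ker\alpha$ and $\im\beta$ the filtrations induced from $M$. Then $\gr(\ker\alpha)\subset\ker(\gr\alpha)$ and $\gr(\im\beta)\supset\im(\gr\beta)$. So $\gr D=\gr(\ker\alpha)/\gr(\im\beta)$ is a subquotient of $\T^{1-i}(\gr M)$. It is a subquotient as an $S_0$-module, because $\nu_O$ commutes with $\alpha$ and $\beta$ and has symbol $y_O$. Thus $\gr D$ is finitely generated over $S_0$, and for large $n$ we get
$$
\Fil^n\subset\sum_O\nu_O\Fil^{n-|O|}+\Fil^{n+1}.
$$
It remains to replace $\nu_O$ by $h_O-1\in\n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{adm}]
View the elements of $\pi$ as linear forms on $D$. Each of them kills $\Fil^n$ for large $n$, since it is represented by a vector in some $\Pi[\m^n]$. We claim that for $r\ge1$ every $v\in\pi[\n^r]$ kills $\Fil^{n_0+p(r-1)}$.

Let $n\ge n_0+p(r-1)$. Then $v$ kills $\n\Fil^{n-p}$. This is clear for $r=1$, and for $r>1$ it follows by induction, as $\n v\subset\pi[\n^{r-1}]$. By Lemma \ref{gen}, if $v$ kills $\Fil^{n+1}$ it therefore kills $\Fil^n$. Descending induction on $n$ proves the claim. Hence
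$$
\dim_k\pi[\n^r]\le\dim_kD/\Fil^{n_0+p(r-1)}\le\dim_kM/\m^{n_0+p(r-1)}M .
$$
The group $K^\sigma=\exp(\kk^\sigma)$ is uniform and open in $H$. The case $r=1$ shows that $\pi$ is admissible, and letting $r$ grow gives $\GK\pi\le\GK\Pi$.
\end{proof}

\section{Linkage and parabolic induction}

We keep $G$, $\sigma$ and $H$ as in Theorem \ref{adm}. An irreducible admissible representation of $G$ which is isomorphic to its $\sigma$-conjugate extends to $G\rtimes\cs$ in exactly one way. This follows from Schur's lemma, because $\lambda\mapsto\lambda^p$ is bijective on $k^\times$. So the definition of linkage in the introduction involves no choices. The following lemma produces linked pairs without any assumption of finite length.

\begin{lem}\label{dev}
Let $V$ be an admissible representation of $G\rtimes\cs$, and let $\pi$ be an irreducible subquotient of $\T^iV$. Then $V$ has a $(G\rtimes\cs)$-subquotient $\Pi$, irreducible under $G$, such that $\pi$ is a subquotient of $\T^i\Pi$.
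\end{lem}

\begin{proof}
Every nonzero quotient of $V$ has an irreducible subrepresentation. So $V$ is the union of a well-ordered continuous chain $(V_\alpha)$ with $V_0=0$ and irreducible steps. Let $\alpha$ be minimal such that $\pi$ is a subquotient of $\T^iV_\alpha$. It is not a limit ordinal, since $\pi$ is generated by one vector and $\T^i$ commutes with filtered colimits. By (T1), $\pi$ is then a subquotient of $\T^i\Pi$ for $\Pi=V_\alpha/V_{\alpha-1}$.

Let $\Pi_1\subset\Pi$ be irreducible under $G$. If $\Pi_1$ is not $\sigma$-fixed, then $\Pi=\bigoplus_j\sigma^j\Pi_1$ and $\T^i\Pi=0$, a contradiction. So $\Pi_1$ extends to $G\rtimes\cs$ and $\Pi=\Pi_1\otimes\Hom_G(\Pi_1,\Pi)$. The second factor is an irreducible $k[\sigma]$-module, hence trivial.
\end{proof}

Next we check that Tate cohomology behaves as expected on induced representations. Let $L'/L$ be cyclic of degree $p$, let $G=\bH(L')$ and $H=\bH(L)$, and let $\bP\subset\bH$ be a parabolic subgroup over $L$.

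\begin{prop}\label{ind}
For a representation $\tau$ of $\bP(L')\rtimes\cs$ we have
$$
\T^i\big(\Ind_{\bP(L')}^G\tau\big)\simeq\Ind_{\bP(L)}^H\T^i\tau .
$$
\end{prop}

\begin{proof}
The fixed locus of $\sigma$ on $\bP(L')\backslash G=(\bP\backslash\bH)(L')$ is $\bP(L)\backslash H$. Restriction of functions is a surjection $\Ind_{\bP(L')}^G\tau\to\Ind_{\bP(L)}^H\tau$. Its kernel consists of the sections with compact support in the complement of the fixed locus. A $\sigma$-stable compact open subset of this complement is the disjoint union of the $p$ translates of a compact open set. So the kernel is a filtered union of induced $k[\sigma]$-modules, and restriction is a $\T$-isomorphism. Finally $\Ind_{\bP(L)}^H$ is exact, and $\sigma$ acts on $\Ind_{\bP(L)}^H\tau$ through $\tau$.
\end{proof}

For example, let $\bP$ be a Borel subgroup and $\chi$ a character of its torus over $L$. The Tate cohomology of the principal series of $\chi\circ\mathrm{Norm}_{L'/L}$ is the principal series of $\chi^p=\chi^{(p)}$, in agreement with Langlands base change.

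We end this section with the relation to Clozel's construction. Let $\mathcal{H}$ be an affine group scheme over $\F_p$ and let $V$ be an algebraic representation of $\mathcal{H}_k$. Serre weights are of this form, and so are the reductions of rigid analytic representations, for lattices stable under the integral model of the rigid group. Let $\mathcal{H}(\F_{p^p})$ act on the $p$ factors of $V^{\otimes p}$ through the $p$ embeddings $\F_{p^p}\to k$, and let the Frobenius $\sigma$ permute the factors cyclically. This is the mod $p$ form of Clozel's tensor product.

\begin{lem}\label{clozel}
$\T^i(V^{\otimes p})\simeq V^{(p)}$ as representations of $\mathcal{H}(\F_p)$.
\end{lem}

\begin{proof}
The map $v\mapsto v^{\otimes p}$ is additive modulo norms, and every norm lies in $\im(1-\sigma)$. So it gives an equivariant linear map $V^{(p)}\to\T^i(V^{\otimes p})$. A basis $(e)$ of $V$ gives a basis of $V^{\otimes p}$ which is permuted by $\sigma$, and whose fixed elements are the $e^{\otimes p}$. Hence the map is bijective.
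\end{proof}

\section{Fixed points}\label{fixed}

From now until Section \ref{lgsec} inclusive, $F'/F$, $\bH$, $G$ and $H$ are as in Theorem \ref{main}. By the Hasse principle we mean that $H^1(F,\bH)\to\prod_vH^1(F_v,\bH)$ has trivial kernel. See \cite[Ch.~6]{PR94} for the examples given in the introduction.

Let $X$ be the quotient of $\bH(F\otimes\mathbb{R})$ by a maximal compact subgroup. The corresponding space over $F'$ is $X'=X^p$, with $\sigma$ permuting the factors. Put $d=\dim X'$. We write $\A^\infty_F$ for the finite adeles, and further superscripts omit places.

We fix a tame level $K^p=\prod_{v\nmid p}K_v$, with $K_v\subset\bH(F'\otimes_FF_v)$ compact open and $\sigma$-stable, such that
\begin{itemize}
\item $H^1(\cs,K_v)=1$ for all $v$;
\item $K_{v_0}$ is torsion-free for some place $v_0$, which is never among the places where we use Hecke operators.
\end{itemize}
The first condition is mild. It is automatic at split places, it holds by Lang's theorem at inert places for the integral points of a reductive model, and it holds at any $v$ for a pro-$\ell$ group with $\ell\neq p$. The tame level over $F$ is $U^p=\prod_vU_v$, where $U_v=K_v^\sigma$. The same condition can be arranged at $p$.

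\begin{lem}\label{cofinal}
The $\sigma$-stable compact open subgroups $K_p\subset G$ with $H^1(\cs,K_p)=1$ form a neighborhood basis of the identity.
\end{lem}

\begin{proof}
By the normal basis theorem $\Lie(G)$ is free over $\Q_p[\sigma]$. Choose a free $\Z_p[\sigma]$-lattice $\kk$ in it. For large $n$ the groups $K_n=\exp(p^n\kk)$ are uniform, and $K_n/K_{n+1}\simeq\kk/p\kk$ is free over $\F_p[\sigma]$. Successive approximation gives $H^1(\cs,K_n)=1$.
\end{proof}

For $K=K^pK_p$ with $K_p$ as in the lemma, and $U=K^\sigma$, consider the manifolds
$$
Y_{F'}=\bH(F')\backslash\big(X'\times\bH(\A_{F'}^\infty)/K\big),\qquad
Y_F=\bH(F)\backslash\big(X\times\bH(\A_F^\infty)/U\big).
$$

\begin{lem}\label{fix}
The natural map identifies $Y_F$ with the fixed submanifold $Y_{F'}^\sigma$.
\end{lem}

\begin{proof}
The group $\bH(F')\times K$ acts properly on $Z=X'\times\bH(\A_{F'}^\infty)$. Its stabilizers are finite, hence trivial by the condition at $v_0$. If the orbit of $z\in Z$ is $\sigma$-stable, then $\sigma z=(\gamma,\kappa)z$ for a unique pair $(\gamma,\kappa)$, and $(\gamma,\kappa)^{-1}$ is a cocycle. Since $H^1(\cs,K)=1$, we may move $z$ in its orbit so that $\kappa=1$. Then $\gamma=\sigma(g)g^{-1}$, where $g$ is the adelic component of $z$. So the class of $\gamma^{-1}$ is trivial at all finite places. It is trivial at the infinite places because they split. By the Hasse principle it is trivial, and the orbit meets $Z^\sigma=X\times\bH(\A_F^\infty)$.

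Two points of $Z^\sigma$ in the same orbit differ by a unique element of $\bH(F')\times K$, which must be fixed by $\sigma$. So $Y_F\to Y_{F'}^\sigma$ is bijective. Near a point of $Y_F$ it is modelled on the inclusion $X\subset X'$.
\end{proof}

We need a model of completed cohomology on which Hecke operators act strictly. Let $\Sigma=\{v_1,\ldots,v_m\}$ and put
$$
A_j=\bH(F_{v_j})/U_{v_j},\qquad B_j=\bH(F'\otimes_FF_{v_j})/K_{v_j}=A_j^p,\qquad A=\prod_jA_j,\qquad B=\prod_jB_j .
$$
We view $A_j$ as the diagonal in $B_j$, which is its fixed locus. A Hecke operator at $v_j$ is an endomorphism of the $\bH(F_{v_j})$-representation $k[A_j]$. For a representation $Q$ of $\prod_j\bH(F_{v_j})$ define
$$
C_F(Q)=\tau_{\le d}\varinjlim_{U_p}\Hom_{\bH(F)}\Big(C_*(X,k)\otimes k\big[\bH(\A_F^{\infty\Sigma})/U^{p\Sigma}U_p\big]\otimes Q,\;k\Big),
$$
where $C_*$ denotes singular chains. This is a bounded complex of representations of $H$, and it is an additive contravariant functor of $Q$. Define $C_{F'}(Q)$ in the same way. For representations $Q$ of $\prod_j\bH(F'\otimes_FF_{v_j})$ there is a natural restriction map $C_{F'}(Q)\to C_F(Q)$. Finally put
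$$
C_F=C_F(k[A]),\qquad C_{F'}=C_{F'}(k[B]).
$$
These are the colimits of the truncated singular cochains of $Y_F$ and $Y_{F'}$, so they do not depend on $\Sigma$. Their cohomology groups $\widetilde{H}^i_F$ and $\widetilde{H}^i_{F'}$ are admissible \cite[Sect.~2]{Eme06}.

\begin{prop}\label{smith}
Let $W=\prod_jW_j$ with $W_j\in\{A_j,B_j\}$. Then the restriction maps
$$
C_F(k[W])\longrightarrow C_F(k[A]),\qquad C_{F'}(k[B])\longrightarrow C_F(k[B])
$$
are $\T$-isomorphisms.
\end{prop}

\begin{proof}
At a fixed level $U_p$ the first source is the truncated cochain complex of the manifold
$$
Y(W)=\bH(F)\backslash(Z\times W),\qquad Z=X\times\bH(\A_F^{\infty\Sigma})/U^{p\Sigma}U_p .
$$
The action of $\bH(F)$ on $Z\times W$ is proper. An element of finite order which fixes a point of $Z$ is trivial, by the condition at $v_0$. In particular the action on $Z\times W$ is free.

The automorphism $\sigma$ acts through $W$. Suppose it fixes the class of $(z,w)$, so that $\gamma z=z$ and $\gamma w=\sigma w$ for some $\gamma\in\bH(F)$. Then $\gamma^p$ fixes $(z,w)$, so $\gamma^p=1$, and therefore $\gamma=1$. Thus $Y(W)^\sigma=Y(A)=Y_F$. The first assertion follows from (T5) by passing to the colimit.

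The composite $C_{F'}(k[B])\to C_F(k[B])\to C_F(k[A])$ is the colimit of the restriction maps from $Y_{F'}$ to $Y_F$. It is a $\T$-isomorphism by Lemma \ref{cofinal}, Lemma \ref{fix} and (T5). This gives the second assertion.
\end{proof}

\section{Derived eigenspaces}

We now prove Theorem \ref{main}. Write $Q_j=k[A_j]$ and $P_j=k[B_j]=Q_j^{\otimes p}$. For $i\in\Z/p$ let $x_{j,i}$ be $x_j$ acting on the $i$th factor of $P_j$. These operators commute, so they make $C_{F'}$ a complex of modules over the polynomial ring $R=k[t_{j,i}]$. This structure commutes with $G$, and it is compatible with $\sigma$, which shifts the index $i$. By definition
$$
\bR_{F'}=\Hom_R\big(\mathrm{Kos}(t_{j,i}),C_{F'}\big),
$$
where $\sigma$ acts naturally on the Koszul complex. The first step is to replace the $p$ operators above $v_j$ by their product
$$
\xi_j=\prod_ix_{j,i}=x_j^{\otimes p}.
$$

\begin{lem}\label{koszul}
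Let $\bR'$ be the Koszul complex of $\xi_1,\ldots,\xi_m$ acting on $C_{F'}$. Then $\T^n(\bR_{F'})\simeq\T^n(\bR')$ as representations of $H$.
\end{lem}

\begin{proof}
For a finitely generated $R\rtimes\cs$-module $M$, consider $\Phi(M)=R\!\Hom_R(M,C_{F'})$. It lies in the bounded derived category of representations of $G\rtimes\cs$, because $R$ has finite global dimension. The functor $\Phi$ takes short exact sequences to triangles. It takes modules induced from $R$ to induced complexes, whose Tate cohomology vanishes.

Let $\mathfrak{a}\subset R$ be generated by all the variables, and let $\mathfrak{b}\subset\mathfrak{a}$ be generated by the $m$ products $\prod_it_{j,i}$. Both lists of generators are regular sequences. So $\bR_{F'}=\Phi(R/\mathfrak{a})$ and $\bR'=\Phi(R/\mathfrak{b})$, and it suffices to show that $\T^*\Phi(\mathfrak{a}/\mathfrak{b})=0$.

The module $\mathfrak{a}/\mathfrak{b}$ has a basis of monomials. The support $I$ of such a monomial, meaning the set of variables dividing it, is nonempty and contains no $\sigma$-orbit. In particular $\sigma I\ne I$. The monomials with $|I|\ge r$ span a submodule, and this defines a finite $\sigma$-stable filtration. The $r$th graded piece is the direct sum of the $R$-modules
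$$
\Big(\prod_{t\in I}t\Big)\cdot R/(t:t\notin I),
$$
taken over the supports $I$ of size $r$. These summands are permuted freely by $\sigma$. Hence every graded piece is induced from $R$.
\end{proof}

The second step compares $\xi_j$ with an operator over $F$. Let $\iota_j:Q_j\to P_j$ and $\rho_j:P_j\to Q_j$ be the inclusion and the projection given by $A_j\subset B_j$. They commute with $\bH(F_{v_j})$ and with $\sigma$. Let $x_j^{(p)}$ be the Hecke operator whose matrix in the basis $A_j$ is obtained from that of $x_j$ by raising all entries to the power $p$. Evaluating $x_j^{\otimes p}$ on diagonal basis vectors gives
\begin{equation}\label{brauer}
\rho_j\iota_j=1,\qquad \rho_j\,\xi_j\,\iota_j=x_j^{(p)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
By (\ref{brauer}) we have maps of two-term complexes of representations of $\bH(F_{v_j})\times\cs$,
$$
\big[P_j\xrightarrow{\ \xi_j\ }P_j\big]\ \xleftarrow{\ (\iota_j,1)\ }\ \big[Q_j\xrightarrow{\ \xi_j\iota_j\ }P_j\big]\ \xrightarrow{\ (1,\rho_j)\ }\ \big[Q_j\xrightarrow{\ x_j^{(p)}\ }Q_j\big].
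$$
Take the tensor product over $j$ and call the result $E_1\leftarrow E_2\to E_3$. Apply the functors $C_{F'}$ and $C_F$ to each term and form total complexes. We obtain maps of complexes of representations of $H\times\cs$,
\begin{equation}\label{zigzag}
\bR'=C_{F'}(E_1)\longrightarrow C_F(E_1)\longrightarrow C_F(E_2)\longleftarrow C_F(E_3).
\end{equation}

We claim all three are $\T$-isomorphisms. By (T4) we may check this term by term. For the first map it is the second assertion of Proposition \ref{smith}. Each term of $E_1$, $E_2$ or $E_3$ is a direct sum of modules $k[W]$ as in that proposition. The maps between corresponding summands are tensor products of maps $\iota_j$, $\rho_j$ and identities, so they commute with the inclusions $k[A]\to k[W]$. These inclusions become $\T$-isomorphisms under $C_F$, and the claim follows.

The complex $C_F(E_3)$ is the Koszul complex of the operators $x_j^{(p)}$ on $C_F$, with trivial action of $\sigma$. Raising the values of a cochain to the power $p$ gives an $H$-equivariant isomorphism $C_F^{(p)}\simeq C_F$, which carries $x_j\otimes1$ to $x_j^{(p)}$. Hence $C_F(E_3)\simeq\bR_F^{(p)}$. Combining Lemma \ref{koszul}, (\ref{zigzag}) and (T3) gives
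$$
\T^n(\bR_{F'})\simeq\T^n\big(\bR_F^{(p)}\big)=\bigoplus_iH^i(\bR_F)^{(p)} .
$$
If $\bR_{F'}$ has cohomology $\Pi_{F'}$ in a single degree $b$, the left-hand side is $\T^{n-b}(\Pi_{F'})$. This gives the last assertion.
\end{proof}

\begin{rem}
In the situation of the last assertion, suppose that $\End_G(\Pi_{F'})=k$. Then the action of $\sigma$ on $\Pi_{F'}$ is unique, so $\Pi_F$ is determined by the $G$-representation $\Pi_{F'}$ alone. For such eigenspaces, independence of the global setup over $F'$ implies independence of the global setup over $F$.
\end{rem}

\section{Local-global compatibility and inner forms}\label{lgsec}

Let $\mathcal{S}$ be any set of places $v\nmid p$, different from $v_0$, which split in $F'$ and for which $U_v$ is hyperspecial. Let $\mathbb{T}$ be the tensor product of the spherical Hecke algebras at $v\in\mathcal{S}$. The Hecke algebra over $F'$ at the places above $\mathcal{S}$ is $\mathbb{T}^{\otimes p}$. A system of eigenvalues is a homomorphism $\theta:\mathbb{T}\to k$, and its base change is $\theta'=\theta^{\otimes p}$. The systems $\theta'$ are exactly the $\sigma$-fixed ones. The Hecke algebras act locally finitely on completed cohomology, which is therefore the direct sum of its generalized eigenspaces.

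\begin{proof}[Proof of Theorem \ref{lg}]
Restriction to the fixed locus is a $\T$-isomorphism $C_{F'}\to C_F\simeq C_F^{(p)}$. With (T1) and (T3) this gives an $H$-equivariant spectral sequence
$$
\T^a\big(\widetilde{H}^b_{F'}\big)\Longrightarrow\bigoplus_i\big(\widetilde{H}^i_F\big)^{(p)} .
$$
Let $x$ be a Hecke operator at some $v\in\mathcal{S}$. Then $x^{\otimes p}$ commutes with $\sigma$, so it acts on the spectral sequence. Apply Proposition \ref{smith} with $\Sigma=\{v\}$. It shows that $C_F(\iota)$ and $C_F(\rho)$ induce inverse isomorphisms on Tate cohomology. By (\ref{brauer}), $x^{\otimes p}$ therefore acts on the abutment as $x\otimes1$.

The generalized eigenspaces of $\widetilde{H}^b_{F'}$ whose systems are not fixed by $\sigma$ are permuted freely. Hence
$$
\T^a\big(\widetilde{H}^b_{F'}\big)=\bigoplus_\eta\T^a\big(\widetilde{H}^b_{F',\eta'}\big),
$$
where $\eta$ runs over the systems for $\mathbb{T}$. On the summand indexed by $\eta$, the operator $x^{\otimes p}$ has the single generalized eigenvalue $\eta(x)^p$. On $(\widetilde{H}^i_{F,\theta})^{(p)}$ it has the single generalized eigenvalue $\theta(x)^p$. These agree for all $x$ only if $\eta=\theta$.

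So if $\pi$ is an irreducible subquotient of $\widetilde{H}^i_{F,\theta}$, then $\pi^{(p)}$ is a subquotient of $\T^a(\widetilde{H}^b_{F',\theta'})$ for some $a$ and $b$. Now apply Lemma \ref{dev}.
\end{proof}

We turn to inner forms. Let $c\in\bH(F')$ be a cocycle, so that $(c\sigma)^p=1$ in $\bH(F')\rtimes\cs$. It defines an inner form $\bH_c$ over $F$ with $\bH_c(F')=\bH(F')$, on which the Galois group acts by $\sigma_c(g)=c\,\sigma(g)\,c^{-1}$. Assume that $c$ is trivial away from $p$, meaning that its image in $\bH(\A_{F'}^p)$ is $b^{-1}\sigma(b)$ for some $b$. Here $\A^p_{F'}$ includes the infinite places.

The map $g\mapsto b^{-1}gb$ identifies $\bH(\A_F^p)$ with $\bH_c(\A_F^p)$. We use it to transport the tame level, the maximal compact subgroup at infinity, and the operators $x_j$. This defines a derived eigenspace $\bR_{F,c}$ for $\bH_c$. Let $c_p$ be the image of $c$ in $G$. The element $c_p\sigma\in G\rtimes\cs$ has order $p$, and its centralizer in $G$ is $H_c=\bH_c(F\otimes\Q_p)$.

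\begin{thm}\label{inner}
Suppose $\bH_c$ satisfies the Hasse principle. Then the Tate cohomology of $\bR_{F'}$ with respect to $c_p\sigma$ is, in every degree, isomorphic to $\bigoplus_iH^i(\bR_{F,c})^{(p)}$ as a representation of $H_c$.
\end{thm}

\begin{proof}
View $b$ as an element of $\bH(\A_{F'})$ with trivial component at $p$. Right translation by $b$ identifies the tower of spaces $Y_{F'}$ for $\bH$ with the one for $\bH_c$, compatibly with $G$ and with the Hecke operators. For $g\in\bH(\A_{F'})$ we have
$$
\sigma_c(gb)=c\,\sigma(g)\,\sigma(b)\,c^{-1}=c\cdot\sigma(g)\,c_p^{-1}\cdot b .
$$
As $c\in\bH(F')$, the action of $\sigma_c$ on the second tower corresponds to $g\mapsto\sigma(g)c_p^{-1}$ on the first. This is the action of $c_p\sigma$. Now apply Theorem \ref{main} to $\bH_c$.
\end{proof}

For instance, take $\bH=\PGL_p$ and let $c$ be given by a cyclic algebra for $F'/F$ which is split away from $p$. Then $H_c$ is a product of groups $\PGL_p(F_v)$ and $D_v^\times/F_v^\times$, with $D_v$ a division algebra. The eigenspaces on the two sides of the Jacquet-Langlands correspondence are Tate cohomologies of one and the same complex of local representations.

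\section{The example $\GL_2$}

In this last section we prove Theorem \ref{gl2}. Let $G=\GL_2(L')$ and $H=\GL_2(L)$. Let $\varpi$ be a uniformizer of $L$, hence of $L'$, and let $q$ be the order of the residue field of $L$. Every unramified character of $H$ extends to a $\sigma$-fixed character of $G$. After a twist we may thus assume that $\varpi$ acts trivially on $\pi$. Put $\tau=\pi^{(p)}$.

The action on the tree gives decompositions \cite[II.1.4]{Ser80}
$$
H/\varpi^{\Z}=H_0*_{H_{01}}H_1,\qquad G/\varpi^{\Z}=G_0*_{G_{01}}G_1 .
$$
Here $G_0=\GL_2(\OO_{L'})$, the group $G_{01}$ is the Iwahori subgroup, and $G_1$ is generated by $G_{01}$ and $\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$. These are $\sigma$-stable compact groups, with fixed points $H_0$, $H_{01}$ and $H_1$. We have
$$
[H_0:H_{01}]=q+1,\qquad[G_0:G_{01}]=q^p+1,\qquad[H_1:H_{01}]=[G_1:G_{01}]=2 .
$$
For a compact group $\Gamma$, let $C(\Gamma)$ be the space of locally constant functions $\Gamma\to k$, with $\Gamma$ acting by right translations.

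\begin{proof}[Proof of Theorem \ref{gl2}]
We first enlarge $\tau$. Choose a large even integer $n_0$, and put $n=n_0(q+1)$ and $n_1=n/2$. By admissibility there are $H_i$-equivariant embeddings $\tau\hookrightarrow\Omega_i=C(H_i)^{n_i}$ for $i=0,1$. Coset representatives for $H_i/H_{01}$ identify both $\Omega_i$ with $C(H_{01})^n$ as representations of $H_{01}$. Dually we get two surjections $k[[H_{01}]]^n\to\tau^\vee$. The ring $k[[H_{01}]]$ is semiperfect, so the uniqueness of projective covers and the Krull-Schmidt theorem show that they differ by an automorphism.

Thus there is a matrix $\phi\in\GL_n(k[[H_{01}]])$, acting on $C(H_{01})^n$ by left translations, which carries the first embedding to the second. Gluing $\Omega_0$ and $\Omega_1$ along $\phi$ gives a representation $\Omega$ of $H$ containing $\tau$.

We now lift $\Omega$ to $G\rtimes\cs$. Put $e=n_0(q^p-q)/p$, which is an even integer. Consider the following representations of $G_0\rtimes\cs$ and $G_1\rtimes\cs$:
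$$
\Omega_0'=C(G_0)^{n_0},\qquad\Omega_1'=C(G_1)^{n_1}\oplus C(G_1\rtimes\cs)^{e/2}.
$$
The $\sigma$-fixed cosets in $G_i/G_{01}$ are those which meet $H_i$, and for them we use the representatives chosen above. Each free orbit of cosets contributes a copy of $C(G_{01}\rtimes\cs)$. Counting, we find that for both $i$
$$
\Omega_i'\simeq C(G_{01})^n\oplus C(G_{01}\rtimes\cs)^e
$$
as representations of $G_{01}\rtimes\cs$.

Let $r_i:\Omega_i'\to\Omega_i$ be restriction of functions from $G_i$ to $H_i$, extended by zero on the second summand of $\Omega_1'$. This map is equivariant for $H_i\times\cs$. In the coordinates above it is restriction from $G_{01}$ to $H_{01}$ on the first summand, and zero on the second. As in the proof of Proposition \ref{ind}, it is surjective and its kernel is a filtered union of induced $k[\sigma]$-modules. So it is a $\T$-isomorphism.

Through the inclusion $k[[H_{01}]]\subset k[[G_{01}]]$, the matrix $\phi$ acts on $C(G_{01})^n$ by left translations. This action commutes with $G_{01}\rtimes\cs$ and with restriction to $H_{01}$. Gluing $\Omega_0'$ and $\Omega_1'$ along $\phi\oplus1$ therefore gives an admissible representation $\Omega'$ of $G\rtimes\cs$. The maps $r_i$ glue to an $H$-equivariant $\T$-isomorphism $\Omega'\to\Omega$. Hence
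$$
\pi^{(p)}\subset\Omega\simeq\T^0\Omega',
$$
and Lemma \ref{dev} provides an irreducible admissible $\Pi$ linked to $\pi$.

Finally, let $\Pi$ be $\sigma$-fixed and not supersingular. By \cite{BL94} it is a constituent of a unique principal series, whose inducing character is then fixed by $\sigma$. Moreover, either $\Pi$ is this principal series, or it is a one-dimensional subrepresentation of it, or it is the quotient by such a subrepresentation. By Proposition \ref{ind} and (T1), every irreducible subquotient of $\T^i\Pi$ is a character or a constituent of a principal series of $H$. So $\Pi$ is not linked to a supersingular representation.
\end{proof}

\begin{thebibliography}{DDMS99}

\bibitem[BL94]{BL94} L. Barthel and R. Livn\'e, \emph{Irreducible modular representations of $\GL_2$ of a local field}, Duke Math. J. 75 (1994), 261--292.

\bibitem[BP12]{BP12} C. Breuil and V. Pa\v{s}k\={u}nas, \emph{Towards a modulo $p$ Langlands correspondence for $\GL_2$}, Mem. Amer. Math. Soc. 216 (2012).

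\bibitem[Clo14]{Clo14} L. Clozel, \emph{Formes modulaires sur la $\Z_p$-extension cyclotomique de $\Q$}, Pacific J. Math. 268 (2014).

\bibitem[Clo17]{Clo17} L. Clozel, \emph{Globally analytic $p$-adic representations of the pro-$p$-Iwahori subgroup of $\GL(2)$ and base change, I}, Bull. Iranian Math. Soc. 43 (2017).

\bibitem[Clo18]{Clo18} L. Clozel, \emph{Globally analytic $p$-adic representations of the pro-$p$ Iwahori subgroup of $\GL(2)$ and base change, II}, in: Cohomology of arithmetic groups, Springer, 2018.

\bibitem[DDMS99]{DDMS99} J. Dixon, M. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem[Eme06]{Eme06} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006), 1--84.

\bibitem[Fen24]{Fen24} T. Feng, \emph{Smith theory and cyclic base change functoriality}, Forum Math. Pi 12 (2024).

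\bibitem[GN22]{GN22} T. Gee and J. Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).

\bibitem[LS24]{LS24} A. Lahiri and C. Sorensen, \emph{Rigid vectors in $p$-adic principal series representations}, Israel J. Math. (2024); arXiv:2205.02952.

\bibitem[Pas04]{Pas04} V. Pa\v{s}k\={u}nas, \emph{Coefficient systems and supersingular representations of $\GL_2(F)$}, M\'em. Soc. Math. Fr. 99 (2004).

\bibitem[PR94]{PR94} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Ray20]{Ray20} J. Ray, \emph{Globally analytic principal series representation and Langlands base change}, Pacific J. Math. 307 (2020).

\bibitem[Ron16]{Ron16} N. Ronchetti, \emph{Local base change via Tate cohomology}, Represent. Theory 20 (2016).

\bibitem[Ser80]{Ser80} J.-P. Serre, \emph{Trees}, Springer, 1980.

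\bibitem[Sor26]{Sor26} R. Sorgdrager, \emph{Gelfand-Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.

\bibitem[TV16]{TV16} D. Treumann and A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016), 177--228.

\end{thebibliography}

\end{document}
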